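\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\RR{\mathbb{R}}
\def\XX{\mathbb{X}}
\def\O{\Omega}
\def\n{\nabla}
\def\la{\lambda}
\def\ep{\varepsilon}
\def\<{\langle}
\def\>{\rangle}
\def\one{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\tn}{tn}

\begin{document}

\title{A nonlinear Reilly formula and its applications to Alexandrov's theorem and the volume preserving mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the weighted Reilly formula of Qiu and Xia to vector fields and combine it with a Dirichlet problem whose flux saturates. This gives a Heintze--Karcher type inequality in space forms with no sign condition on the mean curvature. We deduce that a domain of bounded perimeter whose mean curvature is $\delta$-close to a constant in $L^1$ is $O(\sqrt\delta)$-close to a union of equal balls. In $\RR^n$ we prove the sharp quadratic Alexandrov inequality, and we show that every volume preserving flat flow approaches a union of equal balls. These two results hold in all dimensions and were known for $n\le3$.
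\end{abstract}

\section{Introduction}

Reilly \cite{Re} derived Alexandrov's soap bubble theorem from an integral formula and a Dirichlet problem, and Ros \cite{Ros} obtained the Heintze--Karcher inequality in the same way. We begin with some notation. Let $\O$ be a relatively compact open set in a Riemannian manifold of dimension $n\geq3$, with boundary $M$ and outward unit normal $\nu$. We write $H=\dv_M\nu$ for the sum of the principal curvatures, $|\O|$ for the volume and $P(\O)$ for the area of $M$. Integrals are taken with respect to the Riemannian measures.

Let $\XX$ be the simply connected space form of curvature $K\in\{0,1,-1\}$. Let $\sn$ solve $\sn''+K\sn=0$, $\sn(0)=0$, $\sn'(0)=1$, and put $\cs=\sn'$ and $\tn=\sn/\cs$. Qiu and Xia \cite{QX} carried the Reilly--Ros argument over to $\XX$ by inserting the weight $V=\cs\dist(\cdot,o)$, where $o$ is a fixed point. For $f=0$ on $M$ their formula reads
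\begin{equation}\label{QX}
\int_\O V\big((\Delta f+Knf)^2-|\n^2f+Kfg|^2\big)=\int_M VH|\n f|^2 .
\end{equation}
This gave a new proof of Brendle's inequality \cite{Br} in space forms. The formula was later extended by Li and Xia \cite{LX}.

We are interested in boundaries whose mean curvature is only close to a constant. Ciraolo and Maggi \cite{CM} showed that uniform closeness forces $\O$ to be near a union of equal balls. Delgadino, Maggi, Mihaila and Neumayer \cite{DMMN} allowed $L^2$ closeness, assuming a positive lower bound for $H$. Poggesi \cite{Po} allowed an $L^1$ type deviation. His constants depend on the diameter and on a gradient bound for the torsion function, which a lower bound for $H$ provides. The compactness theorem of Delgadino and Maggi \cite{DM} assumes convergence of the perimeters. Without such extra hypotheses, the best results that we know are the following.

\medskip
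\noindent{\bf Theorem A} (Julin--Niinikoski \cite{JN}). {\it Let $\O\subset\RR^n$ be a bounded $C^2$ set with $P(\O)\le P_0$ and $|\O|\ge1/P_0$. If $\|H-\la\|_{L^{n-1}(M)}$ is small for some $\la\in\RR$, then $\O$ is close to a union of disjoint equal balls, in distance and in perimeter, with error $C\|H-\la\|_{L^{n-1}}^{q}$ for some $q=q(n)>0$.}

\medskip
\noindent{\bf Theorem B} (Julin--Morini--Oronzio--Spadaro \cite{JMOS}). {\it Let $\O\subset\RR^3$ be a $C^2$ set with $|\O|=|B_1|$ and $P(\O)\le2^{1/3}P(B_1)-\sigma$, where $\sigma>0$. Then $P(\O)-P(B_1)\le C(\sigma)\|H-\overline H\|^2_{L^2(M)}$, where $\overline H$ is the average of $H$.}
\medskip

Both theorems were proved in order to study the volume preserving mean curvature flow, whose normal velocity is $\overline H-H$. Convex initial data converge to a ball \cite{Hu}. General data may develop singularities, and one uses the weak solutions called flat flows \cite{MSS,Ju}. These are expected to approach unions of equal balls. This was proved for $n\le3$ in \cite{JN}, with exponential rates in \cite{JMPS} and, for a single ball, in \cite{JMOS}. In higher dimensions it is known for a fixed time step \cite{MPS} and for a diffuse interface model \cite{BMR}. To our knowledge it has remained open for the flow itself when $n\ge4$. The obstacle is that the flow controls only $\|H-\overline H\|_{L^2}$, which is then weaker than the norm in Theorem A, and gives no lower bound for $H$.

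We solve this problem, starting from a nonlinear form of Reilly's formula, which we state with a weight as in \eqref{QX}.

\begin{theorem}\label{T1}
Let $M$ be $C^2$, let $V>0$ be any smooth function on $\overline\O$, and put $L=\n V/V$. Let $W$ be a $C^1$ vector field on $\overline\O$ with $W=-w\nu$ on $M$, and define $A(Z)=\n_ZW+\<W,Z\>L$. Then
\begin{equation}\label{reilly}
\int_\O V\big((\tr A)^2-\tr(A^2)\big)=\int_MVHw^2+\int_\O\big(V\Ric-\n^2V+\Delta V g\big)(W,W).
\end{equation}
Suppose moreover that $W=\Phi(|p|)p/|p|$ with $p=V\n u$ and $u\in C^2(\overline\O)$, where $\Phi$ is smooth, $\Phi'>0$ and $\Phi(t)=t$ near $0$. Then the eigenvalues of $A$ are real, so that $\tr(A^2)\ge(\tr A)^2/n$.
\end{theorem}

The choice $\Phi(t)=t$, $u=f/V$ in $\XX$ returns \eqref{QX}. We shall instead take $\Phi$ almost bounded.

For the next theorem fix $P_0,\rho>0$. If $K\neq0$, fix also $R>0$, and if $K=1$ assume $\rho,R<\pi/2$. Put $\tau=\tn\rho$ and $\la=(n-1)/\tau$, the mean curvature of a sphere of radius $\rho$, and let $V=\cs\dist(\cdot,o)$.

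\begin{theorem}\label{T2}
Let $\O\subset\XX$ have $C^{2,\alpha}$ boundary and $P(\O)\le P_0$. If $K\ne0$, assume $\O\subset B_R(o)$. Then, with $C=C(n,P_0,\rho,R)$,
\begin{equation}\label{HK}
n\int_\O V\le\tau\int_MV+C\int_M(\la-H)^+ .
\end{equation}
If $\delta>0$ and
\begin{equation}\label{dev}
\int_M(\la-H)^++\Big(\tau\int_MV-n\int_\O V\Big)^+\le\delta,
\end{equation}
then there are points $a_1,\dots,a_N$, with $0\le N\le C$, such that
\begin{gather}
\Big\|\one_\O-\sum_{i=1}^N\one_{B_\rho(a_i)}\Big\|_{L^1}+\big|P(\O)-NP(B_\rho)\big|\le C\sqrt\delta,\label{close}\\
\int_M\min\big\{1,\dist\big(\exp_x(-\rho\nu),\{a_1,\dots,a_N\}\big)\big\}^2\le C\delta.\label{tilt}
\end{gather}
\end{theorem}

Estimate \eqref{close} also says that the balls overlap in volume at most $C\sqrt\delta$. When $K\ne0$, Minkowski's formula bounds the left side of \eqref{dev} by $C\|H-\la\|_{L^1}$. When $K=0$ and $\rho=n|\O|/P(\O)$, the second term in \eqref{dev} vanishes and we recover the deviation used in \cite{Po}. In $\RR^n$ the constant $\la$ may in fact be arbitrary.

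\begin{theorem}\label{T3}
Let $\O\subset\RR^n$ be a bounded $C^{2,\alpha}$ set with $|\O|=|B_1|$ and $P(\O)\le P_0$. Suppose that $\|H-\la\|_{L^1(M)}\le\delta$ for some $\la\in\RR$ and $\delta>0$. Then there are $N\ge1$ and $a_1,\dots,a_N\in\RR^n$ such that, with $r=N^{-1/n}$,
\[
\Big\|\one_\O-\sum_{i=1}^N\one_{B_r(a_i)}\Big\|_{L^1}+\big|P(\O)-N^{1/n}P(B_1)\big|\le C(n,P_0)\sqrt\delta .
\]
\end{theorem}

\begin{theorem}\label{T4}
Let $\O\subset\RR^n$ be a bounded $C^{2,\alpha}$ set with $|\O|=|B_1|$ and $P(\O)\le2^{1/n}P(B_1)-\sigma$, where $\sigma>0$. Then for every $\la\in\RR$,
\[
P(\O)-P(B_1)\le C(n,\sigma)\int_M(H-\la)^2 .
\]
\end{theorem}

\begin{theorem}\label{T5}
Let $E(t)$ be a volume preserving flat flow in $\RR^n$, $n\ge3$, starting from a bounded set $E_0$ of finite perimeter with $|E_0|=|B_1|$. There is an integer $N\ge1$ such that, with $r=N^{-1/n}$,
\[
\lim_{t\to\infty}\ \inf_{a_1,\dots,a_N}\Big\|\one_{E(t)}-\sum_{i=1}^N\one_{B_r(a_i)}\Big\|_{L^1}=0 .
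\]
If $N=1$, which is the case whenever $P(E_0)<2^{1/n}P(B_1)$, then $E(t)$ converges exponentially fast in $L^1$ to a fixed ball.
\end{theorem}

Compared with Theorem A, Theorem \ref{T3} lowers $L^{n-1}$ to $L^1$, and its rate does not depend on the dimension. The exponent $1$ is the lowest possible. Indeed, rounding the edge of an intersection of two equal balls makes $\int|H-\la|^p$ arbitrarily small for each $p<1$. Closeness in Hausdorff distance cannot be expected, as one sees by adding a tiny distant ball. In Theorem \ref{T4}, ellipsoids show that the power of the deviation is optimal, and two disjoint equal balls show that the perimeter threshold is optimal. We do not claim that the rate $\sqrt\delta$ is sharp, and we do not decide whether the centers in Theorem \ref{T5} converge when $N\geq2$.

Our proof, like that of \cite{QX}, combines a Reilly formula, a Dirichlet problem, and an Obata type theorem. For $K\neq0$ it uses their weight $V$. With the linear problem, the error term is $\int_MV(\la-H)^+|\n f|^2$, and $|\n f|$ is huge near small holes of $\O$. We therefore solve
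\begin{equation}\label{dir}
\left\{\begin{array}{rcll}
\dv(VW)&=&-nV&\text{in }\O,\\
u&=&0&\text{on }M,
\end{array}\right.
\qquad W=\Phi(V|\n u|)\frac{\n u}{|\n u|},
\end{equation}
where $\Phi$ is linear up to a threshold and almost constant for large arguments. The field $W$ is still normal along $M$, but its length there is now essentially bounded, whatever the shape of $\O$. Fields of this form, and Newton's inequality for their derivatives, are familiar from overdetermined problems; see Cianchi and Salani \cite{CS}. The new point is the use of saturation to remove all pointwise control of $H$.

Section 2 contains the proof of Theorem \ref{T1}. Sections 3 and 4 prove Theorem \ref{T2}. Theorems \ref{T3} and \ref{T4} are proved in Section 5, where small singular sets are allowed, and Theorem \ref{T5} in Section 6.

\section{Nonlinear Reilly formula}

Put $D=\tr A=V^{-1}\dv(VW)$. For smooth $W$, the Ricci identity gives
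\begin{align*}
\dv(VDW)&=VD^2+VW(\dv W)+V\<L,\n_WW\>+\n^2V(W,W)-V\<L,W\>^2,\\
\dv(V\n_WW)&=V\tr\big((\n W)^2\big)+VW(\dv W)+V\Ric(W,W)+V\<L,\n_WW\>,\\
\dv(|W|^2\n V)&=|W|^2\Delta V+2V\<\n_LW,W\>.
\end{align*}
Since $\tr(A^2)=\tr((\n W)^2)+2\<\n_LW,W\>+\<L,W\>^2$, subtracting the last two lines from the first yields
\[
\dv\big(V(DW-\n_WW-|W|^2L)\big)=V\big(D^2-\tr(A^2)\big)-\big(V\Ric-\n^2V+\Delta Vg\big)(W,W).
\]
The integrated identity involves only first derivatives of $W$, so it holds for $W\in C^1(\overline\O)$ by approximation. If $W=-w\nu$ on $M$, then
\[
\<DW-\n_WW-|W|^2L,\nu\>=-w\big(\dv W-\<\n_\nu W,\nu\>\big)=-w\dv_MW=Hw^2 .
\]
This proves \eqref{reilly}.

For the second assertion let $f=Vu$ and $B=\n^2f-(f/V)\n^2V$. This is a symmetric endomorphism, and $\n_Zp=BZ-\<p,Z\>L$. Where $\Phi$ is the identity, it follows that
\begin{equation}\label{AB}
A=B.
\end{equation}
At any other point write $p=t\theta$ with $|\theta|=1$ and $t>0$. Then $\n_ZW=S\n_Zp$, where
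\[
S=\frac{\Phi(t)}t(I-\theta\otimes\theta)+\Phi'(t)\,\theta\otimes\theta
\]
is symmetric and positive definite. Therefore
\[
AZ=SBZ-\<p,Z\>\Big(S-\frac{\Phi(t)}tI\Big)L=SBZ-\big(t\Phi'(t)-\Phi(t)\big)\<L,\theta\>\<\theta,Z\>\theta .
\]
As $\theta=S\theta/\Phi'(t)$, we have $A=SB'$ with $B'$ symmetric. Thus $A$ is similar to the symmetric endomorphism $S^{1/2}B'S^{1/2}$. \qed

\section{Heintze--Karcher type inequality}

In this section and the next we work in the setting of Theorem \ref{T2}. Constants $c,C>0$ depend only on $n,P_0,\rho,R$. We have $|\O|\le C$, and $c\le V\le C$ and $|L|\le C$ on $\O$. Also $\n^2V=-KVg$, so the last integral in \eqref{reilly} vanishes. For Lipschitz $\varphi$ we have
\begin{equation}\label{fried}
\int_\O|\varphi|\le C\Big(\int_\O|\n\varphi|+\int_M|\varphi|\Big).
\end{equation}
For $K=0$ this is the Sobolev inequality for $\varphi\one_\O$ together with H\"older's inequality. For $K\neq0$ it follows by integrating $\dv(|\varphi|\n V)$.

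By \eqref{fried} there is $C_1\le C$ such that $n\int_\O V|u|\le C_1\int_\O V|\n u|$ whenever $u=0$ on $M$. We fix
\begin{equation}\label{Lam}
\Lambda=4C_1+1+2\tau+2\tau^2\sup_\O|L| .
\end{equation}

\begin{proposition}\label{P1}
For each $\beta>0$ there are $f\in C^2(\overline\O)$ and $w:M\to[0,2\Lambda]$ with the following properties. We have $f\ge0$ in $\O$ and $f=0$ on $M$. On $M$ we have $w=|\n f|$ where $|\n f|\le\Lambda$, and $w\ge\Lambda$ elsewhere. Finally, with $T=\n^2f+(1+Kf)g$,
\begin{equation}\label{main}
\int_{\{|\n f-fL|\le\Lambda\}}V|T|^2+\la\int_MV(w-\tau)^2\le\ep^2,
\end{equation}
where
\begin{equation}\label{eps}
\ep^2:=\int_MV(\la-H)w^2+(n-1)\Big(\tau\int_MV-n\int_\O V\Big)+\beta .
\end{equation}
\end{proposition}

\begin{proof}
Choose a smooth $\Phi_0$ with $\Phi_0(t)=t$ on $[0,\Lambda]$, $0\le\Phi_0'\le1$ and $\Phi_0\le2\Lambda$. For $0<s\le\frac12$ let $\Phi(t)=(1-s)\Phi_0(t)+st$. Both $\Phi'$ and $\Phi(t)/t$ lie in $[s,1]$. So \eqref{dir} is a uniformly elliptic problem in divergence form with smooth coefficients and natural growth. It has a solution $u\in C^{2,\alpha}(\overline\O)$ \cite[Chapter 15]{GT}, and $u\ge0$ by the maximum principle. Put $f=Vu$ and $p=V\n u=\n f-fL$. On $M$ we have $|p|=|\n f|$ and $W=-w_s\nu$, where $w_s=\Phi(|p|)$.

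We apply Theorem \ref{T1}. Here $\tr A=-n$, so $\tr(A^2)-n\ge0$ everywhere. Where $|p|\le\Lambda$, \eqref{AB} gives $A+I=T$, and hence $\tr(A^2)-n=|T|^2$. The divergence theorem gives $\int_MVw_s=n\int_\O V$. Inserting this in \eqref{reilly} and using $\la\tau=n-1$, we obtain
\begin{multline}\label{ident}
\int_\O V\big(\tr(A^2)-n\big)+\la\int_MV(w_s-\tau)^2\\
=\int_MV(\la-H)w_s^2+(n-1)\Big(\tau\int_MV-n\int_\O V\Big).
\end{multline}
For $K=0$ and linear $\Phi$ this is an identity of Magnanini and Poggesi \cite{MP}.

It remains to truncate $w_s$. We write $C_\O$ for constants that may depend on the shape of $\O$, but not on $s$. Testing \eqref{dir} with $u$ gives
\[
\int_\O|p|\Phi(|p|)=n\int_\O Vu\le\frac\Lambda4\int_\O|p| .
\]
Since $t\Phi(t)\ge\frac\Lambda2t-\Lambda^2+st^2$, it follows that $\int_\O(|p|+s|p|^2)\le C_\O$.

Let $F(t)=\int_0^t\Phi$, and extend $\nu$ to a $C^1$ field $Y$ on $\overline\O$. The equation gives the Rellich identity
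\begin{multline*}
\dv\big(F(|p|)Y-Y(u)VW\big)\\
=F(|p|)\dv Y+\Phi(|p|)|\n u|\,Y(V)+nVY(u)-V\<\n_WY,\n u\>.
\end{multline*}
The right side is at most $C_\O(|p|+s|p|^2)$ in absolute value. Hence
\[
\int_M\big(|p|\Phi(|p|)-F(|p|)\big)\le C_\O .
\]
But $t\Phi(t)-F(t)=\int_0^tr\Phi'(r)\,dr\ge st^2/2$, so $s\int_M|p|^2\le C_\O$.

Now set $w=\min\{w_s,2\Lambda\}$. Then $0\le w_s-w\le s|p|$, and so $\int_M(w_s-w)^2\le C_\O s$. As $H$ is bounded, $\int_MV(\la-H)(w_s^2-w^2)\to0$ when $s\to0$. Also $|w-\tau|\le|w_s-\tau|$. Thus \eqref{ident} implies \eqref{main} for small $s$.
\end{proof}

Since $\ep^2\ge0$ and $w\le2\Lambda$, letting $\beta\to0$ proves \eqref{HK}.

\section{Obata type estimate}

The equation $T=0$ characterizes the functions that arise from balls. The following proposition is a quantitative form of this fact.

\begin{proposition}\label{P2}
Let $f,w,\ep$ be as in Proposition \ref{P1}. Then there are points $a_1,\dots,a_N$, with $N\le C$, for which \eqref{close} and \eqref{tilt} hold with $\ep^2$ in place of $\delta$.
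\end{proposition}

Under \eqref{dev}, the choice $\beta=\delta$ gives $\ep^2\le C\delta$. So this proposition completes the proof of Theorem \ref{T2}.

\begin{proof}
We may assume that $\ep$ is small, since otherwise $N=0$ will do.

\medskip
\noindent\emph{Step 1: the center map.} Let $q=|\n f|^2+2f+Kf^2$, so that $\n q=2T\n f$. Put $\eta=\frac12\min\{\tau^2,1+K\tau^2\}$ and
\[
G=\{x\in\overline\O:\ |q-\tau^2|<\eta,\ 1+Kf>0\}.
\]
Define $e=|q-\tau^2|$ on $G$ and $e=\eta$ on $\overline\O\setminus G$. The function $1+Kf$ can vanish only if $K=-1$, and at such a point $q\ge1>\tau^2+\eta$. Hence $e$ is Lipschitz.

On $G$ we have $f+|\n f|^2\le2\tau^2$. Thus $|\n e|\le C|T|\one_G$, and $|\n f-fL|\le\Lambda$ on $G$ by \eqref{Lam}. On $M$ we have $e\le C|w-\tau|$. So \eqref{main} gives $\int_G|T|^2+\int_Me^2\le C\ep^2$. Applying \eqref{fried} to $e^2$ gives $\int_\O e^2\le C\ep\|e\|_{L^2(\O)}+C\ep^2$. Altogether,
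\begin{equation}\label{small}
\int_G|T|^2+\int_Me^2+\int_\O e^2\le C\ep^2 .
\end{equation}

For $x\in G$ define $r(x)>0$, $d(x)\ge0$ and $a(x)\in\XX$ by
\[
\tn^2r=q,\qquad\tn d=\frac{|\n f|}{1+Kf},\qquad a=\exp_x\Big(d\,\frac{\n f}{|\n f|}\Big).
\]
Here $r,d<\pi/2$ if $K=1$, and $a=x$ if $\n f=0$. These definitions make sense because $(1+Kf)^2+K|\n f|^2=1+Kq\ge c$ on $G$. They say that $f$ has the same value and gradient at $x$ as the function
\[
F_{a,r}=\frac1K\Big(\frac{\cs\dist(\cdot,a)}{\cs r}-1\Big),
\]
which is to be read as $\frac12(r^2-|\cdot-a|^2)$ if $K=0$.

The function $F_{a,r}$ solves $\n^2F+(1+KF)g=0$. The point $a$ depends smoothly on $(x,f,\n f)$, and these data range over a compact set modulo isometries. If we move $x$ and use the data of a fixed $F_{a,r}$, the point $a$ does not change. At $x$, the derivatives of the data of $f$ and of $F_{a,r}$ differ only by $T$. Therefore
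\begin{equation}\label{da}
|\n a|\le C|T|,\qquad|r-\rho|\le Ce\qquad\text{on }G.
\end{equation}
Moreover $d=\dist(x,a(x))\le r$ because $f\ge0$. On $M\cap G$ we have $d=r$ and $a=\exp_x(-r\nu)$.

\medskip
\noindent\emph{Step 2: integration along rays.} We average over geodesics, as in the segment inequality of Cheeger and Colding \cite{CC}. Extend $|T|\one_G$ by zero to $\XX$. For $x\in\O$ and a unit vector $\theta$ at $x$ put
\[
m(x,\theta)=\int_0^{2\rho}(|T|\one_G)(\exp_xs\theta)\,ds,\qquad k(x)^2=e(x)^2+\int_{\mathbb{S}^{n-1}}m(x,\theta)^2\,d\theta .
\]
The geodesic flow preserves the Liouville measure, so \eqref{small} gives
\begin{equation}\label{k}
\int_\O k^2\le C\ep^2 .
\end{equation}
For $b\in\XX$ let $D_b(y)=\min\{1,\dist(a(y),b)\}$ if $y\in G$, and $D_b(y)=1$ at all other points of $\XX$. We claim that if $x\in\O$, $e(x)\le\eta/2$, $d(x)\le\rho/4$ and $b=a(x)$, then
\begin{equation}\label{ray}
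\int_{B_\rho(b)}D_b\le Ck(x).
\end{equation}

Let $\gamma(s)=\exp_xs\theta$ leave $B_\rho(b)$ at time $\ell\le5\rho/4$, and write $m=m(x,\theta)$. Since $\dist(\cdot,b)$ is convex on this ball,
\begin{equation}\label{conv}
\dist(\gamma(s),b)\le\rho-\tfrac12(\ell-s)\qquad(0\le s\le\ell).
\end{equation}
Suppose first that $m\le c_0$, where $c_0$ is a small constant. Let $[0,s_0)\subset[0,\ell)$ be the largest initial interval on which $\gamma$ stays in $G\cap\O$. On $[0,s_0]$ we have
\[
e\le e(x)+Cm\le3\eta/4,\qquad\dist(a(\gamma(s)),b)\le Cm.
\]
If $s_0<\ell$, it follows that $\gamma(s_0)\in M\cap G$. There $d=r\ge\rho-C(e(x)+m)$, so $\dist(\gamma(s_0),b)\ge\rho-C(e(x)+m)$. By \eqref{conv}, $\ell-s_0\le C(e(x)+m)$. Whether or not $s_0<\ell$, we conclude that
\[
\int_0^\ell D_b(\gamma(s))\,ds\le C(e(x)+m).
\]
This inequality is trivial when $m>c_0$. Integration in polar coordinates about $x$ proves \eqref{ray}.

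\medskip
\noindent\emph{Step 3: choice of the balls.} For a small constant $\kappa\le\eta/2$ let
\[
U=\{x\in\O\cap G:\ k(x)\le\kappa,\ d(x)\le\rho/4\}.
\]
Take $x,x'\in U$ and put $b=a(x)$, $b'=a(x')$. Since $\min\{1,\dist(b,b')\}\le D_b+D_{b'}$, \eqref{ray} gives
\begin{equation}\label{overlap}
\min\{1,\dist(b,b')\}\,|B_\rho(b)\cap B_\rho(b')|\le C\big(k(x)+k(x')\big).
\end{equation}
If $\dist(b,b')\le\rho$, the intersection contains a ball of radius $\rho/2$. For small $\kappa$ we then have
\[
\dist(b,b')\le C\big(k(x)+k(x')\big)\le\rho/100.
\]
Hence $\dist(a(x),a(x'))\le\rho$ is an equivalence relation on $U$.

Each class has measure at least $c$. To see this, take $x\in U$ and $b=a(x)$. By \eqref{ray} and \eqref{k}, every $y\in B_{\rho/8}(b)$ outside a set of measure $C\kappa+C\ep^2/\kappa^2$ satisfies $y\in\O$, $D_b(y)<\min\{1,\rho/8\}$ and $k(y)\le\kappa$. Such a point lies in the class of $x$. It suffices to fix $\kappa$ small and then take $\ep$ small.

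So there are $N\le C$ classes $U_1,\dots,U_N$, and by \eqref{k} we can choose $x_i\in U_i$ with $k(x_i)\le C\ep$. Put $a_i=a(x_i)$. From \eqref{ray} and \eqref{overlap},
\begin{gather}
|B_\rho(a_i)\setminus\O|\le C\ep,\qquad|B_\rho(a_i)\cap B_\rho(a_j)|\le C\ep\quad(i\ne j),\label{inner}\\
\dist(a,a_i)\le C(k+\ep)\quad\text{on }U_i.\label{core}
\end{gather}

\medskip
\noindent\emph{Step 4: volume and area.} Let $\psi$ be a smooth function on $[0,\infty)$ that is constant near $0$, and put
\[
\xi_\psi(s)=\sn(s)^{1-n}\int_0^s\psi\,\sn^{n-1}.
\]
The field $Z_b=\xi_\psi(\dist(\cdot,b))\n\dist(\cdot,b)$ depends smoothly on $b$ and has divergence $\psi(\dist(\cdot,b))$. Note that $\xi_\psi(\rho)P(B_\rho)=\int_{B_\rho(b)}\psi(\dist(\cdot,b))$.

Let $\chi=(1-2e/\eta)^+$, and let $\varphi:\overline\O\to[0,1]$ be locally Lipschitz on $G$. We apply the divergence theorem to $\chi\varphi Z_{a(x)}(x)$. On $M\cap G$ we have $Z_{a(x)}(x)=\xi_\psi(r)\nu$. Using \eqref{da} and $1-\chi\le Ce$, we obtain
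\begin{equation}\label{count}
\Big|\int_\O\chi\varphi\,\psi(d)-\xi_\psi(\rho)\int_M\varphi\Big|\le C\int_G\big(\varphi|T|+|\n\varphi|\big)+C\int_M\varphi e .
\end{equation}
We use this for $\psi=1$ and for a fixed $\psi_0\ge0$ that is supported in $[0,\rho/4]$ and equals $1$ near $0$.

First take $\varphi=1$. The choice $\psi=1$ gives
\[
\frac{|\O|}{|B_\rho|}=\frac{P(\O)}{P(B_\rho)}+O(\ep).
\]
The function $\chi\psi_0(d)$ vanishes outside $U\cup\{k>\kappa\}$. So the choice $\psi=\psi_0$, with \eqref{k} and \eqref{core}, gives
\[
\xi_{\psi_0}(\rho)P(\O)\le\sum_i\int_{U_i}\psi_0(\dist(\cdot,a_i))+C\ep\le N\xi_{\psi_0}(\rho)P(B_\rho)+C\ep .
\]
Thus $|\O|\le N|B_\rho|+C\ep$. On the other hand, \eqref{inner} shows that the balls cover a part of $\O$ of volume at least $N|B_\rho|-C\ep$. These facts prove \eqref{close}.

Next take $\varphi=h^2$, where $h=\min\{1,\dist(a,\{a_1,\dots,a_N\})\}$ on $G$ and $h=1$ elsewhere. Write $\|h\|^2=\int_Gh^2+\int_Mh^2$. The right side of \eqref{count} is now at most $C\ep\|h\|$. With $\psi=\psi_0$ we find
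\[
\int_Mh^2\le C\int_U(k+\ep)^2+C|\{k>\kappa\}|+C\ep\|h\|\le C\ep^2+C\ep\|h\| .
\]
With $\psi=1$, and $1-\chi\le Ce$ again, we find $\int_Gh^2\le C\int_Mh^2+C\ep\|h\|$. Hence $\|h\|\le C\ep$. By \eqref{da}, the integrand of \eqref{tilt} is at most $(h+Ce)^2$. This proves \eqref{tilt}.
\end{proof}

\section{Quantitative Alexandrov theorems in $\RR^n$}

From now on $K=0$ and $V=1$. The sets that occur in the construction of flat flows may be singular when $n\ge8$, so we work in a larger class. Call a bounded open set $\O$ of finite perimeter \emph{admissible} if the following two conditions hold.
\begin{itemize}
\item $\O$ is a $C^{2,\alpha}$ domain near each point of $M:=\partial\O\setminus S$, where $S\subset\partial\O$ is compact and $\mathcal H^{n-2}(S)=0$.
\item $H\in L^1(M)$, and $\int_M\dv_MY=\int_MH\<Y,\nu\>$ for every $C^1$ field $Y$ on $\RR^n$.
\end{itemize}
For such sets and all $\la\in\RR$,
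\begin{equation}\label{fv}
\int_M\dv_MY-\la\int_\O\dv Y=\int_M(H-\la)\<Y,\nu\>.
\end{equation}
We shall prove Theorems \ref{T3} and \ref{T4} for all admissible sets. The first lemma replaces Minkowski's formula when there is no bound on the diameter.

\begin{lemma}\label{L1}
Let $\O$ be admissible, with $|\O|\ge v_0>0$, $P(\O)\le P_0$ and $\|H-\la\|_{L^1}\le1$. There is a continuous field $X$, with $X(x)=x$ on $B_3$ and $|X|\le C$, such that
\[
\Big|(n-1)P(\O)-n\la|\O|-\int_M(H-\la)\<X,\nu\>\Big|\le C\int_{M\setminus B_3}|H-\la| .
\]
Here $C=C(n,v_0,P_0)$.
\end{lemma}

\begin{proof}
We first bound $\la$. Let $\zeta$ be an even mollifier at scale $v_0/(4P_0)$, and put $\varphi=\zeta*\one_\O$. Then $\|\varphi-\one_\O\|_{L^1}\le v_0/4$, so $\int|\n\varphi|^2\ge c$ by the Sobolev inequality. The field $Y=-\n(\zeta*\varphi)$ has bounded $C^1$ norm, and $\int_\O\dv Y=\int|\n\varphi|^2$. So \eqref{fv} gives $|\la|\le C$.

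Fix a coordinate $x_i$. Put $M_t=M\cap\{x_i=t\}$, $b(t)=\mathcal H^{n-2}(M_t)$ and
\[
Q(t)=\int_{M_t}\sqrt{1-\nu_i^2}\,d\mathcal H^{n-2}-\la\,\mathcal H^{n-1}(\O\cap\{x_i=t\}).
\]
By the isoperimetric inequality in the slices, $|Q|\le Cb$ almost everywhere on $\{b\le1\}$. By \eqref{fv} and the coarea formula, every locally Lipschitz $\xi$ satisfies
\begin{equation}\label{Q}
\int\xi'Q\,dt=\int_M(H-\la)\xi(x_i)\nu_i,\qquad\text{while}\quad\int Q\,dt=\int_M(1-\nu_i^2)-\la|\O| .
\end{equation}

Let $J=(t_0-1,t_0+1)$ and $\delta_J=\int_{M\cap\{x_i\in J\}}|H-\la|$. Let $\mu(s)$ be the area of $M\cap\{|x_i-t_0|<s\}$. We claim that if $\mu(1)\le c_1$, for a small constant $c_1$, then $\{t\in J:b(t)\le\delta_J\}$ has positive measure. The Michael--Simon inequality \cite[\S18]{Si} gives, for almost every $s\in(0,1)$,
\[
\mu(s)^{\frac{n-2}{n-1}}\le C\big(b(t_0+s)+b(t_0-s)+\mu(s)+\delta_J\big).
\]
The term $\mu(s)$ can be absorbed on the left. Also $b(t_0+s)+b(t_0-s)\le\mu'(s)$. If $b>\delta_J$ almost everywhere on $J$, we get $\mu>0$ and $\mu^{(n-2)/(n-1)}\le C\mu'$. This forces $\mu(1)\ge c$, a contradiction for small $c_1$.

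Put $\ell=10+2P_0/c_1$. For each $j\in\mathbb Z$, the interval $[j\ell+3,(j+1)\ell-3]$ contains an interval $J_j$ as in the claim. Let $I_j\subset J_j$ be the set on which $b\le\delta_{J_j}$. Define $\xi_i$ by
\[
\xi_i(0)=0,\qquad\xi_i'=1-\ell\sum_j\one_{I_j}/|I_j| .
\]
Then $|\xi_i|\le\ell$, and $\xi_i(t)=t$ on $[-3,3]$. Moreover
\[
\Big|\int(1-\xi_i')Q\,dt\Big|\le C\sum_j\delta_{J_j}\le C\int_{M\setminus B_3}|H-\la| .
\]
Summing \eqref{Q} over $i$ proves the lemma with $X=(\xi_1(x_1),\dots,\xi_n(x_n))$.
\end{proof}

\begin{lemma}\label{L2}
Let $\O$ be admissible. There are open sets $\O_j\subset\O$ with $C^{2,\alpha}$ boundaries $M_j$, and sets $M_j'\subset M\cap M_j$ near which $\O_j$ and $\O$ coincide, such that
\[
|\O\setminus\O_j|+\mathcal H^{n-1}(M\setminus M_j')+\int_{M_j\setminus M_j'}(1+H_j^-)\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
Cover $S$ by finitely many open balls $B_{r_l}(c_l)$ that meet $S$ and satisfy $\sum r_l^{n-2}<1/j$. The spheres tangent to a given $C^2$ submanifold form a null set in the space of spheres. So after small perturbations, made one ball at a time, $M$ and these spheres have normal crossings.

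Remove the closed balls from $\O$. The remaining set is $\{\min_l\varphi_l>0\}$, where $\varphi_0$ is a $C^{2,\alpha}$ defining function for $\O$ away from $S$, and $\varphi_l=|x-c_l|-r_l$ for $l\geq1$. The part of $M$ that was removed has area $o(1)$. The spherical faces contribute at most $C\sum r_l^{n-2}$ to the integral in the statement.

Now replace the minimum by the regularized minimum $m_t$ at scale $t$ \cite[Chapter I, Lemma 5.18]{De}. This is a smooth concave function of the $\varphi_l$ and lies between $\min\varphi_l-t$ and $\min\varphi_l$. Its partial derivatives are nonnegative with sum $1$, and it does not depend on those $\varphi_l$ that exceed the minimum by more than $2t$. By transversality, $|\n m_t|\ge c_j$ on $\{m_t=0\}$ for small $t$. By concavity, $\n^2m_t\le C_jI$ there. So the mean curvature of $\{m_t=0\}$ is bounded below independently of $t$. The rounded part lies in finitely many uniformly Lipschitz graphs, within distance $C_jt$ of the edges, so its area tends to $0$ with $t$. We take $\O_j=\{m_t>0\}$ for $t$ sufficiently small.
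\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
We may assume that $\delta$ is small, since otherwise $N=1$ will do. Lemma \ref{L1} gives
\begin{equation}\label{mink}
\big|(n-1)P(\O)-n\la|\O|\big|\le C\delta.
\end{equation}
In particular $c\le\la\le C$. Put $\rho=(n-1)/\la$. For large $j$, the set $\O_j$ of Lemma \ref{L2} satisfies \eqref{dev} with $C\delta$ in place of $\delta$. Its volume and perimeter differ from those of $\O$ by at most $\delta$. By scaling, the constants of Theorem \ref{T2} are uniform for $c\le\rho\le C$. Hence \eqref{close} holds for $\O$. It follows that $N\rho^n=1+O(\sqrt\delta)$. Thus $N\ge1$ and $|\rho-N^{-1/n}|\le C\sqrt\delta$, so we may replace $\rho$ by $N^{-1/n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
We may assume that $\delta_2=\|H-\la\|_{L^2(M)}$ is small in terms of $n$ and $\sigma$. By \eqref{mink}, $c\le\la\le C$. After a dilation by a bounded factor we have $\la=n-1$ and $\rho=\tau=1$. It suffices to bound $P(\O)-n|B_1|^{1/n}|\O|^{(n-1)/n}$ by $C\delta_2^2$.

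Apply Propositions \ref{P1} and \ref{P2} to $\O_j$ with $\beta=1/j$, obtaining $w$, $\ep$ and $N$. Since $w$ is uniformly bounded, \eqref{eps} and Lemma \ref{L2} give
\begin{equation}\label{e2}
\ep^2\le\int_{M_j'}(\la-H)w^2+(n-1)\big(P(\O)-n|\O|\big)+o(1)
\end{equation}
as $j\to\infty$. By \eqref{mink}, $\ep^2\le C\delta_2+o(1)$. By \eqref{close}, $N\ge1$, and the isoperimetric ratio of $\O_j$ is $N^{1/n}+O(\ep)$ times that of a ball. The perimeter hypothesis therefore forces $N=1$ for large $j$.

Move the origin to $a_1$ and put $y=\min\{1,|x-\nu|\}$ on $M_j$. Estimates \eqref{main} and \eqref{tilt} give
\begin{equation}\label{y}
\int_{M_j}\big((w-1)^2+y^2\big)\le C\ep^2 .
\end{equation}
Let $X$ be the field of Lemma \ref{L1} for $\O$ and this origin. Where $y<1$ we have $x\in B_2$ and $\<X,\nu\>-1=\<x-\nu,\nu\>$. Hence, on $M_j$,
\[
|w^2-\<X,\nu\>|+\one_{\RR^n\setminus B_3}\le C\big(|w-1|+y\big).
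\]
We insert Lemma \ref{L1} in \eqref{e2}, and use $\int_{M\setminus M_j'}|H-\la|=o(1)$, to get
\[
\ep^2\le\int_{M_j'}(\la-H)\big(w^2-\<X,\nu\>\big)+C\int_{M_j'\setminus B_3}|H-\la|+o(1)\le C\delta_2\ep+o(1).
\]
Therefore $\ep^2\le C\delta_2^2+o(1)$.

We finish with a comparison used by Fusco and Julin \cite{FJ}. If $|B_s|=|\O_j|$, then $\int_{\O_j}\frac{n-1}{|x|}\le\int_{B_s}\frac{n-1}{|x|}=P(B_s)$. So the divergence theorem and \eqref{y} give
\[
P(\O_j)-P(B_s)\le\frac12\int_{M_j}\Big|\nu-\frac x{|x|}\Big|^2\le2\int_{M_j}y^2\le C\delta_2^2+o(1).
\]
Letting $j\to\infty$ completes the proof.
\end{proof}

\section{Volume preserving mean curvature flow}

We use the scheme of Mugnai, Seis and Spadaro \cite{MSS}, with the exact volume constraint as in Julin \cite{Ju}. Given a time step $h>0$ and the set $E_{k-1}$, let $E_k$ minimize
\[
P(E)+\frac1h\int_E\bar d_{k-1}\qquad\text{among sets with }|E|=|E_0|,
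\]
where $\bar d_{k-1}$ is the signed distance to $E_{k-1}$. Put $E^h(t)=E_{\lfloor t/h\rfloor}$. A \emph{flat flow} is a family $E(t)$ such that $E^{h_j}(t)\to E(t)$ in $L^1$ for every $t\ge0$, along some sequence $h_j\to0$.

Write $\mathcal D_k=h^{-1}\int_{E_k\triangle E_{k-1}}|\bar d_{k-1}|$. We need the following known properties of the scheme \cite{MSS,Ju}. They hold in every dimension, for small $h$ and $k\geq2$, with constants independent of $h$ and $k$.
\begin{itemize}
\item[(a)] $E_k$ is a bounded almost minimizer of the perimeter. Its boundary is $C^{2,\alpha}$ outside a closed set of dimension at most $n-8$, and its distributional mean curvature is $H=\la_k-\bar d_{k-1}/h$ for a constant $\la_k$. In particular $E_k$ is admissible.
\item[(b)] $\mathcal D_k\le P(E_{k-1})-P(E_k)$ and $h\int_{\partial E_k}(H-\la_k)^2\le C\mathcal D_k$.
\item[(c)] $|E_k\triangle E_{k-1}|\le C(\ell+h\mathcal D_k/\ell)$ for $0<\ell\le c\sqrt h$.
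\end{itemize}
Given Theorems \ref{T3} and \ref{T4}, we can argue as in \cite{JN,JMPS,JMOS}.

\begin{proof}[Proof of Theorem \ref{T5}]
The functions $p_j(t)=P(E^{h_j}(t))$ are nonincreasing and at most $P(E_0)$. Along a subsequence they converge pointwise to a function $p(t)$, which has a limit $p_\infty$ as $t\to\infty$. Fix $t\ge2$ and put
\[
\omega=\omega(t)=p(t-1)-p_\infty+e^{-t}.
\]
For large $j$, by (b), the sum of the $\mathcal D_k$ with $kh_j\in[t,t+1]$ is at most $2\omega$. Summing (c) with $\ell=h_j\sqrt\omega$ gives
\begin{equation}\label{cauchy}
|E^{h_j}(s)\triangle E^{h_j}(t)|\le C\sqrt\omega\qquad(t\le s\le t+1).
\end{equation}
By (b) again, there is $s_j\in[t,t+1]$ such that $E^{h_j}(s_j)$ satisfies $\|H-\la\|_{L^2}^2\le C\omega$ for some $\la$.

By Theorem \ref{T3}, this set is $C\omega^{1/4}$-close to $N_j$ balls of radius $N_j^{-1/n}$, and
\[
|p_j(s_j)-N_j^{1/n}P(B_1)|\le C\omega^{1/4}.
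\]
Also $|p_j(s_j)-p_\infty|\le2\omega$ for large $j$. Since $\omega(t)\to0$, it follows that $p_\infty=N^{1/n}P(B_1)$ for an integer $N\ge1$, and that $N_j=N$ when $t$ and then $j$ are large. Using \eqref{cauchy} and letting $j\to\infty$, we see that the infimum in Theorem \ref{T5} is at most $C\omega(t)^{1/4}$ for large $t$. This proves the first assertion. If $P(E_0)<2^{1/n}P(B_1)$, then $p_\infty\le P(E_0)$ forces $N=1$.

Assume now that $N=1$. There are $t_0$ and $\sigma>0$ such that $p_j(t_0)\le2^{1/n}P(B_1)-\sigma$ for all large $j$. For $kh_j>t_0$, Theorem \ref{T4} and (b) give
\[
P(E_k)-P(B_1)\le\frac C{h_j}\big(P(E_{k-1})-P(E_k)\big).
\]
Iterating and letting $j\to\infty$, we obtain $\omega(t)\le Ce^{-ct}$. By \eqref{cauchy}, $E(t)$ converges exponentially fast in $L^1$. The limit is a unit ball by the first assertion.
\end{proof}

\end{document}
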